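\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}\newcommand{\TT}{\mathsf T}\newcommand{\hh}{\mathsf h}
\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\re}{Re}
\title{The Maxwell Bethe--Sommerfeld problem for continuous media.\\ Generic counterexamples and the H\"older exponent $1/2$}
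\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Ammari, Gao and Qiu constructed planar periodic divergence-form operators with measurable coefficients and infinitely many spectral gaps. They conjectured that continuous coefficients allow only finitely many gaps, both for these operators and for the three-dimensional Maxwell operator. We disprove both parts of the conjecture. In every dimension $d\ge2$ and for every $\alpha<1/2$, a generic $\alpha$-H\"older coefficient matrix produces infinitely many gaps. So does a generic continuous scalar permittivity in the full Maxwell system with permeability one. For additive media we prove that the exponent $1/2$ is sharp.
\end{abstract}

\begin{quotation}\small
\noindent\textit{Keywords.} Bethe--Sommerfeld conjecture, Maxwell's equations, H\"older coefficients, complete spectral gaps, low-contrast media.

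\noindent\textit{2020 Mathematics Subject Classification.} Primary 35P05. Secondary 35B27, 35Q61.
\end{quotation}

\section{Introduction and main results}

We study the self-adjoint operators
\[
 H_{A,\rho}=-\rho^{-1}\diver(A\nabla)\ \text{ on }\R^d,\qquad H_A=H_{A,1},\qquad
 \cM_\eps=\curl\,\eps^{-1}\curl\ \text{ on }\R^3,
\]
the last one acting on divergence-free fields. The coefficients are real, symmetric, bounded and uniformly positive. They are $\Z^d$-periodic unless another period is named. An operator \emph{has infinitely many gaps} if its spectrum has a sequence of bounded gaps tending to infinity, or equivalently, contains no half-line.

For $0\le\alpha<1$, let $c^\alpha$ be the closure of the smooth periodic functions in the $C^\alpha$ norm. Thus $c^0$ consists of all continuous periodic functions. For $\alpha>0$, membership in $c^\alpha$ means that $|f(x)-f(y)|=o(|x-y|^\alpha)$ uniformly.

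\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0\le\alpha<1/2$. Let $\mathcal X^\alpha$ be the set of real symmetric positive definite matrix fields with entries in $c^\alpha$. The fields $A$ for which $H_A$ has infinitely many gaps form a dense $G_\delta$ subset of $\mathcal X^\alpha$ in the $C^\alpha$ norm.
\end{theorem}

The second result concerns isotropic media, including the full Maxwell system.

\begin{theorem}\label{thm:iso}
Each of the following is a dense $G_\delta$ subset of the positive continuous periodic scalar functions, in the uniform norm:
\begin{enumerate}
\item[(i)] the set of $a$ on $\R^d$, $d\ge2$, for which $H_{aI}$ has infinitely many gaps;
\item[(ii)] the set of $\eps$ on $\R^3$ for which $\cM_\eps$ has infinitely many gaps.
\end{enumerate}
\end{theorem}

In particular, nonmagnetic isotropic crystals of arbitrarily small contrast can have a complete three-dimensional band gap. The third result identifies the critical regularity in a separable class.

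\begin{theorem}\label{thm:sharp}
Let $d\ge2$ and $\rho(x)=\rho_1(x_1)+\dots+\rho_d(x_d)$, with each $\rho_j$ positive and $1$-periodic.
\begin{enumerate}
\item[(i)] If $0\le\alpha<1/2$, then $H_{I,\rho}$ has infinitely many gaps for a dense $G_\delta$ set of positive tuples $(\rho_j)\in(c^\alpha)^d$.
\item[(ii)] If every $\rho_j$ belongs to $c^{1/2}$, then $\sigma(H_{I,\rho})$ contains a half-line.
\end{enumerate}
\end{theorem}

\subsection{Background}

The Bethe--Sommerfeld conjecture predicts finitely many gaps for periodic operators in dimension at least two. It holds for Schr\"odinger operators with smooth electric and magnetic potentials \cite{Pa,PS}; see the survey \cite{Ku16}. Kuchment posed it for Maxwell operators \cite[Conjecture 7.8]{Ku01}. Vorobets \cite{Vo} proved it for $H_{I,\rho}$ in the plane when $\rho$ is additive and sufficiently smooth. Theorem~\ref{thm:sharp} determines how far that hypothesis can be lowered on the H\"older scale.

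The closest earlier work is that of Ammari, Gao and Qiu \cite{AGQ}. They proved that, in a suitable class of bounded measurable planar coefficients, infinitely many gaps occur generically in the $L^1$ metric. They also announced a three-dimensional Maxwell counterexample. Their method inserts rescaled copies of a high-contrast crystal into thin layers, and so gives no control of continuity. In \cite[Section 1.3]{AGQ} they conjecture that $\sigma(H_A)$ contains a half-line for every continuous planar $A$, and that $\sigma(\cM_\eps)$ does for every continuous scalar $\eps$. Theorems~\ref{thm:main} and~\ref{thm:iso} show that both statements fail generically.

Complete photonic gaps at arbitrarily low contrast were predicted heuristically in \cite{Ma}. Recent numerical designs reach the index ratio $1.55$ \cite{It}. We are not aware of an earlier proof.

\subsection{Main idea of the proof and outline}

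From \cite{AGQ} we take the following scheme: a gapped seed medium insulates the period cell, eigenvalue counting produces a gap, and Baire's theorem concludes. Three further ingredients allow us to run it with perturbations that are uniformly small.

\begin{itemize}
\item[(i)] \emph{A seed of low contrast} (Section~\ref{sec:seed}). A Bragg mirror of amplitude $m$ reflects an energy window of width about $m$ within a length about $1/m$. Hence a length slightly above $m^{-2}$ suffices to reflect all energies in a bounded range. This is the origin of the exponent $1/2$. The construction is a quantitative form of Avila's concatenation \cite{Av,DFL}. Sums of such thin spectra were used in \cite{DFG}.
\item[(ii)] \emph{Flat walls} (Section~\ref{sec:wall}). After a small perturbation, any smooth medium is Euclidean near a wall enclosing the cell. This is an explicit H\"older version of a special case of holonomic approximation \cite{EM}.
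\item[(iii)] \emph{A Maxwell seed} (Section~\ref{sec:maxwell}). Witten's deformation \cite{Wi} of $\curl\curl$ is exactly separable, but it is not a dielectric medium. We reproduce it to high order by weak, rapidly oscillating gratings. The computation is a two-scale expansion \cite{BLP}, used in the spirit of the perturbative gadgets of \cite{KKR}.
\end{itemize}
Theorems~\ref{thm:main}, \ref{thm:iso} and \ref{thm:sharp} are proved in Sections~\ref{sec:insert}, \ref{sec:iso} and \ref{sec:sharp}, respectively.

\subsection{Perspectives}

Sharpness of the exponent $1/2$ is proved only for additive media. We do not know whether a general Lipschitz or smooth coefficient can have infinitely many gaps. In Theorem~\ref{thm:iso} we obtain continuity but no H\"older exponent.

\subsection{Notation and preliminaries}

We write $D=-\ii\nabla$. The symbol $O(L^{-\infty})$ means $O(L^{-k})$ for every $k$. A \emph{Bloch solution} is a nonzero solution that is quasi-periodic with real quasi-momentum.

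We use two standard consequences of Floquet theory \cite{Ku16}. First, $\lambda$ lies in the spectrum of a periodic scalar elliptic operator exactly when the eigenvalue equation has a Bloch solution. For $\cM_\eps$ and $\lambda>0$, the equation is $\curl\curl u=\lambda\eps u$. Second, by the min--max principle, the condition $\lambda\notin\sigma$ is open under uniform perturbation of the coefficients.

Consequently, for each $R$, the coefficients whose spectrum misses a point above $R$ form an open set. Their intersection over integers $R$ is the set of coefficients with infinitely many gaps. Each of our coefficient classes is open in a Banach space. By Baire's theorem, every genericity statement above therefore reduces to the following claim:
\begin{equation}\label{eq:baire}
\text{\emph{arbitrarily near each smooth coefficient, there is one with a resolvent point above $R$.}}
\end{equation}

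\section{A separable seed of low contrast}\label{sec:seed}

Fix $0<\beta<1/2$ and $e_*\ge2$. Let $L$ be large and put $m=L^{-\beta}$. Constants do not depend on $L$.

\begin{lemma}\label{lem:blocks}
There are a real function $W\in C_c^\infty(0,L)$ and a number $\tau=O(L^{-\infty})$ such that
\begin{equation}\label{eq:W}
 |W|\le C\sqrt m,\qquad |W^{(j)}|\le C_jm\quad(j\ge1),
\end{equation}
and $q=W^2-W'$ has the following property. For each $e\le e_*$ there are intervals $I^0\subset I\subset(0,L)$, with $|I^0|=1$, such that every solution of $-u''+qu=eu$ on $I$ satisfies
\begin{equation}\label{eq:barrier}
 \|u\|_{H^1(I^0)}\le\tau\|u\|_{L^2(I)}.
\end{equation}
\end{lemma}

\begin{proof}
\step1 Let $\kappa^2\ge10m$ and consider $-\partial^2+2m\cos2\kappa t$ with antiperiodic conditions on $(0,\pi/\kappa)$. The test function $\sin\kappa t$ shows that the first eigenvalue is at most $\kappa^2-m$. On its orthogonal complement, write $u=x\phi+u_\perp$, where $\phi$ is the normalized function $\cos\kappa t$ and $u_\perp$ contains the higher harmonics. The quadratic form is at least
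\[
 (\kappa^2+m)|x|^2-2m|x|\|u_\perp\|+(9\kappa^2-2m)\|u_\perp\|^2\ge(\kappa^2+0.9m)\|u\|^2.
\]
The interval between the first two antiperiodic eigenvalues is a gap. Hence $(\kappa^2-m,\kappa^2+0.9m)$ lies in a gap of the operator on $\R$.

Define
\[
 W_0=\sqrt{10m},\qquad W_n=-\frac m{\kappa_n}\sin2\kappa_nt,\quad \kappa_n^2=nm,\quad 10\le n\le\lceil e_*/m\rceil,
\]
and let $T_n=-\partial^2+W_n^2-W_n'$ on $\R$. For $n\ge10$ we have $0\le W_n^2\le m/10$. Thus $\dist(e,\sigma(T_n))\ge0.4m$ when $|e-nm|\le m/2$. The same bound holds for $T_0$ when $e\le9.5m$. These ranges cover $(-\infty,e_*]$.

\step2 Divide $(0,L)$ into equal intervals, one for each $n$. Their length is $\ell\asymp Lm$. On the $n$th interval, let $W$ be $W_n$ times a cutoff that equals one on the middle half $I_n$ and has derivatives $O(\ell^{-j})$. Since $\ell^{-1}\le\sqrt m$ for large $L$, \eqref{eq:W} follows.

\step3 We apply the Combes--Thomas argument \cite{CT}. Given $e$, choose $n$ as in Step 1 and let $I=I_n$. The operator $(T_n-e)^{-1}:H^{-1}\to H^1$ has norm at most $C/m$. Conjugation by $\exp(\gamma\varphi)$, with $|\varphi'|\le1$, changes $T_n:H^1\to H^{-1}$ by $O(\gamma)$. The resolvent bound therefore survives for $\gamma=cm$.

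Let $\chi$ cut off within unit distance of the ends of $I$. Then $(T_n-e)(\chi u)=-2(\chi'u)'+\chi''u$ is supported near those ends and has $H^{-1}$ norm at most $C\|u\|_{L^2(I)}$. Take $\varphi=\dist(\cdot,\R\setminus I)$ and let $I^0$ be the central unit interval. We obtain \eqref{eq:barrier} with $\tau=Cm^{-1}\exp(-cL^{1-2\beta})$.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $\hh=-\partial^2+V$, where $V$ is real and $P$-periodic, $L\le P\le CL$, $|V|\le C$, and $V=q$ on $(0,L)$.
\begin{enumerate}
\item[(i)] The set $\sigma(\hh)\cap(-\infty,e_*]$ lies within $C\tau$ of a set of $O(L)$ points.
\item[(ii)] Let $e\le e_*$ and $\dist(e,\sigma(\hh))\ge g>0$. If $X,Y$ are half-lines at distance at least $2P$, then $\|\one_X(\hh-e)^{-1}\one_Y\|\le C\tau g^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $u$ be a Bloch solution at energy $e\le e_*$, normalized on a period. Let $\vartheta$ rise from $0$ to $1$ in $I^0$ and return to $0$ in $I^0+2P$. Then $\|\vartheta u\|\ge1$, while $\|(\hh-e)\vartheta u\|\le C\tau$ by \eqref{eq:barrier}. So $e$ is within $C\tau$ of the Dirichlet spectrum of $\hh$ on $(0,3P)$. That spectrum has $O(L)$ points below $e_*+1$.

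(ii) Let $u=(\hh-e)^{-1}\one_Yf$. Some period translate of $I$ lies between $X$ and $Y$. Take $\vartheta$ equal to $1$ on $X$ and $0$ on $Y$, varying only in the corresponding translate of $I^0$. Then $(\hh-e)\vartheta u=[\hh,\vartheta]u$. Hence $\|\vartheta u\|\le C\tau g^{-1}\|u\|\le C\tau g^{-2}\|f\|$.
\end{proof}

Let $\hh_1,\dots,\hh_d$ be such operators and put $\Sigma_j=\sigma(\hh_j)\cup\{0\}$. Fix $E_0$, and take $e_*$ large in terms of $E_0$ and the bound on the potentials. By (i), the part of $\Sigma_1+\dots+\Sigma_d$ below $E_0+2$ lies within $O(\tau)$ of $O(L^d)$ points. So for large $L$ there is an interval $J$ with
\begin{equation}\label{eq:J}
 J\subset[E_0,E_0+L^{-1}],\qquad |J|=g:=L^{-d-2},\qquad \dist(J,\Sigma_1+\dots+\Sigma_d)\ge g.
\end{equation}

Except in Section~\ref{sec:sharp}, we extend $W$ and $q$ with period $L$, and take $\hh_j=-\partial^2+q\ge0$ and $E_0=1$. Our seed is
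\[
 S=-\Delta+q(y_1)+\dots+q(y_d).
\]

\begin{proposition}\label{prop:seed}
Let $E\in J$, and let $Q_r$ denote concentric coordinate cubes of half-side $r$, with arbitrary center. If $Sv=Ev$ on $Q_{5L}$, then
\[
 \|v\|_{H^1(Q_L)}\le O(L^{-\infty})\|v\|_{L^2(Q_{5L})},
\]
uniformly in $E$ and in the center.
\end{proposition}

\begin{proof}
Write $S=\hh_j+S'$, where $S'\ge0$ acts in the other variables. For $s\in\sigma(S')$, the number $e=E-s$ satisfies the hypotheses of Lemma~\ref{lem:thin}(ii). By the spectral theorem for $S'$, the resolvent $(S-E)^{-1}$ has norm at most $C\tau g^{-2}$ between coordinate half-spaces at distance $2L$.

Take $\chi=1$ on $Q_{4L}$, supported in $Q_{4L+1}$. Then $\chi v=(S-E)^{-1}[S,\chi]v$. Caccioppoli's inequality gives $\|[S,\chi]v\|\le C\|v\|_{L^2(Q_{5L})}$. This source is supported in $2d$ half-spaces at distance $2L$ from $Q_{2L}$, so $v$ satisfies the claimed bound in $L^2(Q_{2L})$. A second use of Caccioppoli's inequality gives the $H^1(Q_L)$ bound.
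\end{proof}

\section{Flat walls in a variable medium}\label{sec:wall}

The seed is built on a constant background. The next lemma supplies coordinates in which a given medium looks constant along a wall.

\begin{lemma}\label{lem:wall}
Let $\Theta$ be a smooth periodic real $d\times d$ matrix field, and let $0\le\alpha<1$ and $\eta>0$. There are a smooth periodic map $F:\R^d\to\R^d$, a smooth periodic matrix field $R$ with $\|R\|_{C^\alpha}<\eta$, and $\chi\in C_c^\infty(\R^d)$ with $\chi=1$ on $[0,1]^d$, such that the Jacobian matrix of $F$ satisfies
\[
 F'=\Theta+R\quad\text{in a neighborhood of }\Gamma:=\supp\nabla\chi.
\]
\end{lemma}

\begin{proof}
Call a set \emph{separated} if it is a union of compact sets $Z_\nu$ with uniformly bounded diameters and mutual distances at least some $\delta\in(0,1]$. Starting from $Z=\varnothing$, we enlarge a separated set $Z$ once for each $i=1,\dots,d$.

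\step1 Choose a finite smooth partition of unity $(\psi_l)$ on the torus, supported in balls of diameter less than $\delta/3$. Choose disjoint closed intervals $J_l\subset(0,1)$, and smooth $1$-periodic functions $\theta_l$ with $\theta_l'=1$ outside $J_l+\Z$. For an integer $N_i$, set
\[
 F^{(i)}(x)=N_i^{-1}\sum_l\theta_l(N_ix_i)\,\psi_l(x)\,\Theta(x)e_i,\qquad
 R^{(i)}=N_i^{-1}\sum_l\theta_l(N_ix_i)\,(\psi_l\Theta e_i)'.
\]
Then $(F^{(i)})'=\Theta e_ie_i^\TT+R^{(i)}$ outside the sets $\supp\psi_l\cap\{N_ix_i\in J_l+\Z\}$. We have $\|R^{(i)}\|_{C^0}=O(N_i^{-1})$ and $\|R^{(i)}\|_{C^1}=O(1)$. By interpolation, we may fix $N_i$ so that $\|R^{(i)}\|_{C^\alpha}<\eta/d$.

\step2 Intersect each lift to $\R^d$ of the support of $\psi_l$ with the layers $\{N_ix_i\in J_l+\Z\}$, and call the result a piece. The distances between different pieces are bounded below, because different indices $l$ use disjoint layers. A piece has diameter less than $\delta/3$, so it comes within $\delta/3$ of at most one $Z_\nu$. Attach it to that $Z_\nu$ if there is one, and keep it as a new member otherwise. The enlarged set is again separated.

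\step3 Put $F=\sum_iF^{(i)}$ and $R=\sum_iR^{(i)}$. Then $F'=\Theta+R$ outside the final closed set $Z$. Let $K$ be the union of $[0,1]^d$ and those $Z_\nu$ that meet it. This set is compact. The other $Z_\nu$ form a closed set disjoint from $K$. Choose $\chi=1$ near $K$ and $\chi=0$ near those other sets.
\end{proof}

\section{Insertion of a high-frequency gap: proof of Theorem~\ref{thm:main}}\label{sec:insert}

We verify \eqref{eq:baire} near a smooth field $A_0$. Fix $\alpha<\alpha'<\beta<1/2$.

\step1 \emph{Flattening.} Apply Lemma~\ref{lem:wall} with $\Theta=A_0^{-1/2}$, and set
\[
 A=\bigl((\Theta+R)^\TT(\Theta+R)\bigr)^{-1},\qquad w=\sqrt{\det A},\qquad U=w^{1/2}H_A(w^{-1/2}).
\]
The field $A$ is smooth and as close to $A_0$ in $C^\alpha$ as we wish. We now keep it fixed.

Near $\Gamma$, the map $z=F(x)$ is a local diffeomorphism, with $F'AF'^{\,\TT}=I$ and $dx=w\,dz$. In these coordinates $H_A=-w^{-1}\diver_z(w\nabla_z)$, and therefore
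\begin{equation}\label{eq:flat}
 w^{1/2}(H_A-U)w^{-1/2}=-\Delta_z.
\end{equation}

\step2 \emph{Insulation.} Let $N=L\log L$ and consider the $\Z^d$-periodic operator
\[
 T=H_A-U+N^2\sum_{j=1}^dq\bigl(NF_j(x)\bigr).
\]
Suppose that $E\in J$ and $N^2E\in\sigma(T)$. Let $u$ be a Bloch solution, normalized on the unit cell. By \eqref{eq:flat}, near $\Gamma$ the function $v=w^{1/2}u$ solves $Sv=Ev$ in the variable $y=NF(x)$.

By compactness, there is $r>0$ such that each point of $\Gamma$ has a neighborhood of this kind which $F$ maps diffeomorphically onto a cube of half-side $r$, centered at its image. For large $L$ we have $Nr>5L$, so Proposition~\ref{prop:seed} applies. The wall $\Gamma$ is covered by $O((\log L)^d)$ preimages of cubes $Q_L$. Thus $\|u\|_{H^1(\Gamma)}=O(L^{-\infty})$, and
\[
 \|(T-N^2E)(\chi u)\|=O(L^{-\infty}),\qquad \|\chi u\|\ge1.
\]

It follows that $N^2E$ is within $O(L^{-\infty})$ of the Dirichlet spectrum of $T$ on a fixed ball containing $\supp\chi$. This spectrum has $O(N^d)$ points below $3N^2$. Their $O(L^{-\infty})$-neighborhoods cannot cover $N^2J$. Hence there is $\lambda\in N^2J$ outside $\sigma(T)$.

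Write $T-\lambda=H_A-\lambda\rho$, where
\[
 \rho=1+\lambda^{-1}\Bigl(U-N^2\sum_jq(NF_j)\Bigr).
\]
Since $|q|+|q'|\le Cm$, we have $\|\rho-1\|_{C^{\alpha'}}\le CmN^{\alpha'}\to0$. The equation $H_Au=\lambda\rho u$ has no Bloch solution, so $\lambda\notin\sigma(H_{A,\rho})$.

\step3 \emph{Removing the density.} We solve a prescribed Jacobian equation, as in \cite{DM}. The map $\phi\mapsto\det(I+\nabla^2\phi)$ sends periodic $C^{2,\alpha'}$ functions of mean zero to $C^{\alpha'}$ functions of mean one. Its derivative at zero is $\Delta$, which is an isomorphism between the mean-zero spaces.

Let $\bar\rho$ be the mean of $\rho$. The inverse function theorem gives $\phi$, tending to zero in $C^{2,\alpha'}$ as $L\to\infty$, such that $\Phi(x)=x+\nabla\phi(x)$ satisfies $\det\Phi'=\rho/\bar\rho$. The map $\Phi$ is a diffeomorphism commuting with integer translations. Changing variables in the quadratic forms shows that $H_{A,\rho}$ is unitarily equivalent to $H_{\widetilde A}$, where
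\[
 \widetilde A\circ\Phi=\rho^{-1}\,\Phi'A\,\Phi'^{\,\TT}.
\]
Since $A$ is smooth, $\widetilde A\to A$ in $C^{\alpha'}$, and $C^{\alpha'}\subset c^\alpha$. Moreover, $\lambda\notin\sigma(H_{\widetilde A})$ and $\lambda\ge N^2\to\infty$. This proves \eqref{eq:baire} and the theorem. \qed

\section{Maxwell seeds of arbitrarily low contrast}\label{sec:maxwell}

\begin{proposition}\label{prop:maxseed}
For every $\delta>0$ there is a smooth real symmetric matrix field $\eps_s$ on $\R^3$, periodic with respect to a cubic lattice, such that $|\eps_s-I|\le\delta$ and $1\notin\sigma(\cM_{\eps_s})$.
\end{proposition}

\subsection{Roadmap of the proof}

Take $d=3$ and $\beta=1/4$, and put $\cL_0=\curl\curl-1$. In this section, periodicity refers to $L\Z^3$ and norms are taken over a period cell. An operator is called \emph{real} if it commutes with complex conjugation. The first lemma provides a gapped target.

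\begin{lemma}\label{lem:target}
There is a real, formally symmetric, periodic first-order differential operator $T$ with the following properties. Its coefficients, and their derivatives of each order, are $O(L^{-1/8})$. For every smooth quasi-periodic $f$, the equation $(\cL_0+T)\phi=f$ has a smooth solution with the same quasi-momentum, and
\[
 \|\phi\|_{H^r}\le C_rL^5\|f\|_{H^{r+2}}\qquad(r\ge0).
\]
\end{lemma}

The gap of this target is a fixed power of its contrast. It is therefore enough to reproduce $T$ to a high finite order. Fix $M=200$. Let $\cJ$ be the real vector space of $3\times3$ matrix polynomials $\sigma(\zeta)$ of degree at most $M$ that are Hermitian for $\zeta\in\R^3$ and satisfy $\sigma(-\zeta)=\overline{\sigma(\zeta)}$.

For $p\in\R^3\setminus\{0\}$ and $v\in\C^3$, let $\varphi_{p,v}(\zeta)$ be the Taylor polynomial of degree $M$ of $f_v(p+\zeta)$, where $f_v(\eta)=|v^\TT\eta|^2/|\eta|^2$. Set
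\[
 \sigma_{p,v}(\zeta)=\varphi_{p,v}(\zeta)\,\bar vv^\TT+\varphi_{p,v}(-\zeta)\,v\bar v^\TT\in\cJ.
\]
This will be the effective symbol of one grating.

\begin{lemma}\label{lem:span}
There are nonzero $p_1,\dots,p_n\in\mathbb Q^3$, with the $2n$ vectors $\pm p_i$ distinct, and $v_1,\dots,v_n\in\C^3$, such that the polynomials $\sigma_i=\sigma_{p_i,v_i}$ span $\cJ$ and
\begin{equation}\label{eq:isotropic}
 \sum_i\sigma_i(\zeta)=a(|\zeta|^2)I+b(|\zeta|^2)\zeta\zeta^\TT
\end{equation}
for some real polynomials $a,b$.
\end{lemma}

For large $L$, choose $h\asymp L^{-1/32}$ so that all the functions $e^{\ii p_i\cdot x/h}$ are periodic.

\begin{lemma}\label{lem:match}
There are a smooth real symmetric periodic matrix field $V$ with $\|V\|_\infty=O(h)$, a periodic differential operator $\mathcal K$, and a Fourier multiplier $B$ whose symbol is $I+O(h^2)$ on $\{|\xi|\le2\}$, such that
\[
 \|(\cL_0+V)\mathcal K\phi-B(\cL_0+T)\phi\|\le Ch^{M-1}\|\phi\|_{H^r}
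\]
for all smooth quasi-periodic $\phi$. Here $r$ and $C$ do not depend on $L$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:maxseed}]
Set $\eps_s=I-V$, and suppose that $(\cL_0+V)u=0$ has a Bloch solution with $\|u\|=1$. Let $f$ be the part of $u$ with frequencies $|\xi|\le2$. On the other frequencies, $\cL_0$ has an inverse of norm at most one. Thus $\|u-f\|=O(h)$.

Solve $(\cL_0+T)\phi=f$ by Lemma~\ref{lem:target}. Then $\|\phi\|_{H^r}\le CL^5\le Ch^{-160}$. Testing the equation for $u$ against $\mathcal K\phi$ gives
\[
 0=\langle u,(\cL_0+V)\mathcal K\phi\rangle=\langle u,Bf\rangle+O(h^{M-161})=1+O(h).
\]
This is impossible for large $L$.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:target}]
Let $\mathbf W=(W(x_1),W(x_2),W(x_3))$, and define $\nabla_W=\nabla+\mathbf W$ and $\curl_W=\curl+\mathbf W\times$. Since $\mathbf W$ is a gradient, $\curl_W\nabla_W=0$. The associated Witten Laplacians are
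\[
 \Delta^0=\nabla_W^*\nabla_W=S,\qquad
 \Delta^1=\curl_W^*\curl_W+\nabla_W\nabla_W^*=S\,I+2\diag\bigl(W'(x_j)\bigr).
\]
Each diagonal entry of $\Delta^1$ is a sum of three one-dimensional operators in separate variables. Each of these is $(\partial+W)^*(\partial+W)$ or $(\partial+W)(\partial+W)^*$, and the two have the same nonzero spectrum. By \eqref{eq:J}, any $E\in J$ is therefore at distance at least $L^{-5}$ from $\sigma(\Delta^0)\cup\sigma(\Delta^1)$.

Fix such an $E$ and define $T$ by $\cL_0+T=\curl_W^*\curl_W-E$. The coefficient bounds follow from \eqref{eq:W} and $|E-1|\le1/L$. Given $f$, put
\[
 \phi=(\Delta^1-E)^{-1}\bigl(f-E^{-1}\nabla_W\nabla_W^*f\bigr).
\]
The identity $\nabla_W^*\Delta^1=\Delta^0\nabla_W^*$ gives $\nabla_W^*\phi=-E^{-1}\nabla_W^*f$. Hence
\[
 (\cL_0+T)\phi=(\Delta^1-E)\phi-\nabla_W\nabla_W^*\phi=f.
\]
The estimate follows from the resolvent bound and elliptic regularity for $\Delta^1$. Its potential has derivatives bounded uniformly in $L$.
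\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:span}]
\step1 Fix $v\ne0$. We claim that the $\varphi_{p,v}$ with $1<|p|<2$ span the real polynomials of degree at most $M$. Otherwise, some nonzero polynomial $P$ satisfies $P(\partial)f_v=0$ on this annulus. By analyticity, it does so on $\R^3\setminus\{0\}$. The distribution $P(\partial)f_v$ is then supported at the origin, so its Fourier transform is a polynomial.

The matrix $\re(\bar vv^\TT)$ has rank one or two. Hence $f_v=c+Y(\eta)/|\eta|^2$ for a nonzero harmonic quadratic $Y$. Away from the origin, the Fourier transform of $f_v$ is a nonzero multiple of $Y(x)/|x|^5$. So $P(\ii x)Y(x)/|x|^5$ is a polynomial. This is impossible, because $|x|$ is not a rational function.

The matrices $\bar vv^\TT$ span the Hermitian matrices. It follows that the $\sigma_{p,v}$ with $(p,v)\in O:=\{1<|p|<2\}\times\{|v|<1\}$ span $\cJ$.

\step2 The integral $\sigma_*=\int_O\sigma_{p,v}\,dp\,dv$ satisfies $\sigma_*(Q\zeta)=Q\sigma_*(\zeta)Q^\TT$ for every orthogonal $Q$. It therefore has the form on the right of \eqref{eq:isotropic}.

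By Step 1, a nonzero linear functional that is nonnegative on all $\sigma_{p,v}$ is strictly positive on $\sigma_*$. So $\sigma_*$ lies in the interior of the convex cone they generate. It then lies in the interior of a cone generated by finitely many of them. This remains true after a small perturbation that makes the $p_i$ rational and the $\pm p_i$ distinct.

These generators span $\cJ$, and $\sigma_*$ is a combination of all of them with strictly positive coefficients. Since $\sigma_{p,tv}=t^4\sigma_{p,v}$ for $t>0$, the coefficients can be absorbed into the $v_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Let $\cD$ be the algebra of operators $\sum_\gamma a_\gamma(x)(hD)^\gamma$ whose order is bounded, and whose periodic matrix coefficients are bounded with all derivatives, uniformly in $L$. Let $\cN$ consist of the finite sums of terms $h^ja(x)(hD)^\gamma$, with $a$ as before and $j+|\gamma|>M$.

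The set $\cN$ is an ideal, invariant under adjoints and conjugation. Each of its elements is $O(h^{M+1})$ from some $H^r$ to $L^2$. Commutators of scalar coefficients with elements of $\cD$ lie in $h\cD$. Since $L^{-1/8}\asymp h^4$, we have $T\in h^3\cD$. We write $\zeta$ for the symbol of $hD$.

\step1 \emph{The effective operator.} Let $s_i$ be real periodic functions that are $O(h)$ with all derivatives. We take
\[
 V=-h^2a(0)I+h\sum_{i=1}^n(1+s_i(x))\bigl(v_iv_i^\TT e^{\ii p_i\cdot x/h}+\bar v_i\bar v_i^\TT e^{-\ii p_i\cdot x/h}\bigr).
\]
The symbol of $\cL_0$ at $\xi=(p+\zeta)/h$ has inverse
\begin{equation}\label{eq:G}
 \frac{h^2I-(p+\zeta)(p+\zeta)^\TT}{|p+\zeta|^2-h^2}.
\end{equation}
For $p\ne0$, let $G_p\in\cD$ be the Taylor polynomial of \eqref{eq:G} of total degree $M$ in $(h,\zeta)$. Put $G_0=0$. Then
\begin{equation}\label{eq:LG}
 \cL_0\,e^{\ii p\cdot x/h}G_p\in e^{\ii p\cdot x/h}(I+h^{-2}\cN)\qquad(p\ne0).
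\end{equation}

Consider finite formal sums $X=\sum_pe^{\ii p\cdot x/h}X_p$ with $X_p\in\cD$. Multiplication by $V$ acts on them in the obvious way. Let $G$ act by $X_p\mapsto G_pX_p$, and write $\langle X\rangle=X_0$. Applying these operations to the identity, define
\[
 \mathcal K_0=\sum_{j=0}^M(-GV)^j,\qquad
 \cL_{\rm eff}=\cL_0+\sum_{j=0}^{M-1}\bigl\langle V(-GV)^j\bigr\rangle.
\]
By \eqref{eq:LG}, the terms with $p\ne0$ telescope. Since $V(-GV)^M$ is $O(h^{M+1})$, we obtain, for some fixed $r$,
\begin{equation}\label{eq:eff}
 \|(\cL_0+V)\mathcal K_0\phi-\cL_{\rm eff}\phi\|\le Ch^{M-1}\|\phi\|_{H^r}.
\end{equation}

Each average in $\cL_{\rm eff}$ is a sum over closed paths of wave vectors. Taking the adjoint reverses a path, and conjugation replaces each $p$ by $-p$. Thus $\cL_{\rm eff}$ is real and formally symmetric.

At $h=0$, \eqref{eq:G} is minus the orthogonal projection onto $p+\zeta$. The vectors $\pm p_i$ are distinct, so the quadratic term gives
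\begin{equation}\label{eq:lead}
 \cL_{\rm eff}\in\cL_0+h^2\Bigl(\sum_i\sigma_i(hD)-a(0)I\Bigr)+h^3\cD.
\end{equation}
Let $j\ge1$, and let $t_i$ be real periodic functions bounded with all derivatives. The same computation shows that replacing $s_i$ by $s_i+h^jt_i$ changes $\cL_{\rm eff}$ by
\begin{equation}\label{eq:lin}
 2h^{j+2}\sum_it_i(x)\sigma_i(hD)\pmod{h^{j+3}\cD}.
\end{equation}

\step2 \emph{Absorbing the isotropic term.} Define the polynomials $c_1(t)=(a(t)-a(0))/(2t)$ and $c_2=-c_1-b/2$. Let $B=I+Z$, where $Z\in h^2\cD$ has symbol
\[
 h^4c_1(|\zeta|^2)I+h^2c_2(|\zeta|^2)\zeta\zeta^\TT.
\]
The symbol of $\cL_0$ is $h^{-2}(|\zeta|^2I-\zeta\zeta^\TT)-I$. It commutes with that of $Z$, and \eqref{eq:isotropic} gives
\[
 2Z\cL_0\in h^2\Bigl(\sum_i\sigma_i(hD)-a(0)I\Bigr)+h^4\cD,\qquad Z\cL_0Z\in h^4\cD.
\]
Together with \eqref{eq:lead} and $T\in h^3\cD$, this yields
\[
 \mathcal E:=\cL_{\rm eff}-B(\cL_0+T)B\in h^3\cD.
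\]
The operator $\mathcal E$ is real and formally symmetric.

\step3 \emph{Cancelling the error.} Start with $s_i=0$. Suppose that $\mathcal E\in h^{j+2}\cD+\cN$ for some $j\ge1$. Move the terms of degree greater than $M$ into $\cN$, and average over adjoint and conjugation. This gives
\[
 \mathcal E\in h^{j+2}e(x,hD)+h^{j+3}\cD+\cN,\qquad e(x,\cdot)\in\cJ,
\]
where $e$ is periodic and bounded with all derivatives.

The $\sigma_i$ span $\cJ$. Using a fixed linear right inverse, write $e(x,\zeta)=-2\sum_it_i(x)\sigma_i(\zeta)$. By \eqref{eq:lin}, replacing $s_i$ by $s_i+h^jt_i$ puts $\mathcal E$ in $h^{j+3}\cD+\cN$. After $M-2$ such steps, $\mathcal E\in\cN$.

Finally, set $\mathcal K=\mathcal K_0\sum_{j=0}^M(-Z)^j$. We have $B\sum_{j=0}^M(-Z)^j\in I+h^{2M+2}\cD$. The lemma now follows from \eqref{eq:eff}, with a larger $r$.
\end{proof}

\section{Isotropic continuous media: proof of Theorem~\ref{thm:iso}}\label{sec:iso}

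We first insert the Maxwell seed into an arbitrary smooth background. We then remove the anisotropy by homogenization.

\begin{proposition}\label{prop:maxinsert}
Let $\eps_0$ be a smooth positive periodic scalar function and let $0<\delta<1/2$. For every large $N$ there is a smooth periodic symmetric matrix field $\eps$ such that $|\eps-\eps_0I|\le\delta\eps_0$ and $\sigma(\cM_\eps)$ misses a point of $[N^2/4,4N^2]$.
\end{proposition}

\begin{proof}
Let $\mathsf M(E,H)=(\ii\curl H,-\ii\curl E)$ and $\mathsf B=\diag(\eps,I)$. The operator $\mathsf B^{-1}\mathsf M$ is self-adjoint for the weight $\mathsf B$. Its nonzero spectrum consists of the real $\omega\ne0$ with $\omega^2\in\sigma(\cM_\eps)$. Proposition~\ref{prop:maxseed} and scaling therefore give $\gamma>0$ such that
\begin{equation}\label{eq:coercive0}
 \bigl\|\bigl(\mathsf M-N\diag(\eps_s(Nz),I)\bigr)U\bigr\|\ge\gamma N\|U\|\quad\text{on }L^2(\R^3_z).
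\end{equation}

\step1 Apply Lemma~\ref{lem:wall} with $\Theta=\sqrt{\eps_0}\,I$, $\alpha=0$ and a small $\eta$. Set
\[
 \eps(x)=\eps_0(x)\,\eps_s(NF(x)).
\]
Near $x_0\in\Gamma$, change variables to $z=F(x)$, treating $E$ and $H$ as one-forms. Put $n_0=\sqrt{\eps_0(x_0)}$. On a small ball independent of $N$, the permittivity and permeability become
\[
 \frac{F'\eps F'^{\,\TT}}{\det F'}=n_0\eps_s(Nz)+O(\eta),\qquad
 \frac{F'F'^{\,\TT}}{\det F'}=n_0^{-1}I+O(\eta).
\]
Multiplying $E$ by $n_0^{1/2}$ and $H$ by $n_0^{-1/2}$ removes $n_0$.

Fix $\eta<1/2$ small in terms of $\gamma$ and $\eps_0$. Then \eqref{eq:coercive0} gives
\begin{equation}\label{eq:coercive}
 \|(\mathsf M-\omega\mathsf B)U\|\ge cN\|U\|\qquad\text{for }|\omega-N|\le\eta N
\end{equation}
and all $U$ supported in that ball. Commutators of $\mathsf M$ with fixed cutoffs are bounded independently of $N$. By a finite partition of unity, \eqref{eq:coercive} holds for large $N$ and all $U$ supported in a fixed bounded neighborhood of $\Gamma$.

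\step2 Let $U$ be a Bloch solution of $\mathsf MU=\omega\mathsf BU$, normalized on the unit cell, with $|\omega-N|\le\eta N$. Applying \eqref{eq:coercive} with four nested cutoffs gives $\|U\|_{L^2(\Gamma)}=O(N^{-4})$. Thus
\[
 \|(\mathsf M-\omega\mathsf B)(\chi U)\|=O(N^{-4}),\qquad\|\chi U\|\ge1.
\]
Regard $\chi U$ as a field on a fixed torus $\R^3/k\Z^3$ large enough to contain its support. Then $\omega$ is within $O(N^{-4})$ of an eigenfrequency on that torus. By the min--max principle for $\cM_\eps$, there are $O(N^3)$ such eigenfrequencies in $(0,2N]$. Their neighborhoods cannot cover an interval of length $2\eta N$.
\end{proof}

We use the following standard facts about H-convergence of uniformly bounded, uniformly elliptic coefficients \cite{Ta}.
\begin{itemize}
\item[(H1)] It is local, metrizable on bounded domains, and implied by almost everywhere convergence.
\item[(H2)] For continuous $a_0$ and periodic $b$, the coefficients $a_0(x)b(nx)I$ H-converge to $a_0$ times the homogenized matrix of $b$.
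\item[(H3)] Suppose that $A_n$ H-converges to $A$ and $E_n\rightharpoonup E$ in $L^2_{\rm loc}$. If $\curl E_n$ and $\diver(A_nE_n)$ are bounded in $L^2_{\rm loc}$, then $A_nE_n\rightharpoonup AE$.
\end{itemize}
The first assertion below is a small-contrast form of the Marino--Spagnolo theorem \cite{MS}.

\begin{lemma}\label{lem:hom}
Let $a_0>0$ and $A$ be continuous and periodic, with $A$ real symmetric and $|A-a_0I|\le\delta a_0$ for a small $\delta$. There are continuous periodic scalar functions $a_n$ such that $|a_n-a_0|\le C\sqrt\delta\,a_0$ and $a_nI$ H-converges to $A$.

If $\lambda>0$ lies outside $\sigma(H_A)$, then it lies outside $\sigma(H_{a_nI})$ for large $n$. When $d=3$, the same holds for $\cM_A$ and $\cM_{a_n}$.
\end{lemma}

\begin{proof}
\step1 Let $X$ be a constant symmetric matrix with eigenvalues $\mu_j\in[1-\delta,1+\delta]$, and let $\mu=\max_j\mu_j$. In its eigencoordinates put
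\[
 b(y)=\mu\prod_j(1+s_j\cos2\pi y_j),\qquad s_j=\sqrt{1-\mu_j^2/\mu^2}.
\]
Then $|b-1|\le C\sqrt\delta$. The $j$th corrector depends only on $y_j$. So the homogenized matrix is diagonal, with entries $\mu(1-s_j^2)^{1/2}=\mu_j$; that is, it equals $X$.

Approximate $A/a_0$ by matrices that are constant on small cubes. Use (H2) on each cube, and mollify the resulting factor multiplying $a_0$. A diagonal argument based on (H1) gives $a_n$.

\step2 Suppose that $\lambda\in\sigma(H_{a_nI})$ along a subsequence. Bloch solutions $u_n$, normalized on the cell, are bounded in $H^1_{\rm loc}$. Along a further subsequence, their quasi-momenta converge and $u_n\to u\ne0$ in $L^2_{\rm loc}$. By (H3), $u$ is a Bloch solution of $H_Au=\lambda u$.

In the Maxwell case, take Bloch solutions of $\curl\curl E_n=\lambda a_nE_n$, with $\curl E_n$ normalized on the cell. The energy identity bounds $E_n$ in $L^2_{\rm loc}$. The fields $\curl E_n$ are divergence-free and have bounded curls, so they are precompact in $L^2_{\rm loc}$. A weak limit $E$ of $E_n$ is therefore nonzero and quasi-periodic. Since $\diver(a_nE_n)=0$, (H3) gives $\curl\curl E=\lambda AE$. In both cases we reach a contradiction.
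\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Start with a smooth positive scalar function $a_0$. Theorem~\ref{thm:main} in case (i), and Proposition~\ref{prop:maxinsert} in case (ii), give a continuous matrix field within $\delta a_0$ of $a_0I$ that has a resolvent point above $R$. Lemma~\ref{lem:hom} replaces it by a scalar function within $C\sqrt\delta\,a_0$ of $a_0$. Since $\delta$ is arbitrary, \eqref{eq:baire} holds.
\end{proof}

\section{The threshold for additive media: proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

\subsection{Below the exponent $1/2$}

Fix $\alpha<\beta<1/2$. Smooth functions that are constant on some interval $[0,r]$ are dense in $c^\alpha$. We may therefore assume that $\rho_j=c_j$ on $[0,r]$.

Put $N=L/r$. Define $\widetilde\rho_j(t)=c_j-q(Nt)$ on $[0,r]$, and $\widetilde\rho_j=\rho_j$ on the rest of the period. Then $\|\widetilde\rho_j-\rho_j\|_{C^\alpha}\le CmN^\alpha\to0$.

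The operators $\hh_j=-\partial^2+c_j-\widetilde\rho_j(t/N)$ satisfy the hypotheses of Lemma~\ref{lem:thin}, with $P=N$. By \eqref{eq:J} with $E_0=\sum_jc_j$, there is $s\in[0,1/L]$ such that $E_0+s\notin\sum_j\sigma(\hh_j)$. After rescaling, this says that $N^2$ lies outside the spectrum for the density $s+\sum_j\widetilde\rho_j(x_j)$. This proves \eqref{eq:baire}, and hence (i).

\subsection{At and above the exponent $1/2$}

We bound the gaps through the Lyapunov exponent, in the spirit of \cite{MO}.

\begin{lemma}\label{lem:full}
Let $\rho\in c^{1/2}$ be a function of one variable with $\rho\ge b>0$. Let $P=-h^2\partial^2-\rho$ and $I=[-b/2,b/2]$. Then $|I\setminus\sigma(P)|\to0$ as $h\to0$.
\end{lemma}

\begin{proof}
Let $\gamma(z)\ge0$ be the Lyapunov exponent of $Pu=zu$. It is continuous on $\C$ and harmonic off $\sigma(P)$. Put
\[
 \gamma_0(z)=h^{-1}\int_0^1\re\sqrt{-z-\rho}\,dx.
\]
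This function is harmonic in the upper half-plane and vanishes for real $z>-b$. Both functions are $O(1/h)$ on bounded sets.

\step1 Let $\widetilde\rho$ be a mollification of $\rho$ at scale $h$. There is $\delta=o(\sqrt h)$, $\delta>0$, with $\|\rho-\widetilde\rho\|_\infty+h\|\widetilde\rho'\|_\infty\le\delta$.

Let $z=e+\ii y$, with $|e|\le3b/4$ and $0<y\le1$, and put $w_0=\sqrt{-z-\widetilde\rho}$. Then $|w_0|\asymp1$ and $\re w_0\ge cy$. The function $\exp(h^{-1}\int(w_0+w))$ solves $Pu=zu$ provided that
\begin{equation}\label{eq:riccati}
 hw'+2w_0w=-w^2-(\rho-\widetilde\rho)-hw_0'.
\end{equation}
On periodic functions, the inverse of $h\partial+2w_0$ has norm at most $C/y$ in $L^\infty$. If $y\ge C_1\sqrt\delta$ with $C_1$ large, a contraction argument gives a periodic solution with $|w|\le C\delta/y<\re w_0$. Thus $\gamma(z)=h^{-1}\int_0^1\re(w_0+w)$.

Divide \eqref{eq:riccati} by $2w_0$ and integrate over a period. Using $\int w_0'/w_0=0$ and $\int hw'/w_0=\int hww_0'/w_0^2$, we find
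\[
 \int_0^1w=-\int_0^1\frac{\rho-\widetilde\rho}{2w_0}+O(\delta^2y^{-2}).
\]
Also $\sqrt{-z-\rho}=w_0-(\rho-\widetilde\rho)/(2w_0)+O(\delta^2)$. Therefore
\begin{equation}\label{eq:gamma}
 |\gamma(z)-\gamma_0(z)|\le C\delta^2h^{-1}y^{-2}\qquad(y\ge C_1\sqrt\delta).
\end{equation}

\step2 Choose a smooth $\vartheta\ge0$ that equals one on $I$ and is supported in $(-3b/4,3b/4)$. Let $\psi$ be a cutoff supported in $y<1$ that equals one near zero. The function
\[
 \phi(e,y)=\psi(y)\bigl(y\vartheta(e)-y^3\vartheta''(e)/6\bigr)
\]
satisfies $|\Delta\phi|\le Cy^3$. On $y=0$ we have $\phi=0$ and $\partial_y\phi=\vartheta$. Apply Green's formula to $(\gamma-\gamma_0)(\cdot+\ii t)$ and let $t\downarrow0$. Use \eqref{eq:gamma} for $y\ge C_1\sqrt\delta$, and the bound $O(1/h)$ otherwise. This gives
\begin{equation}\label{eq:avg}
 \int_I\gamma(e)\,de\le\iint_{y>0}|\gamma-\gamma_0|\,|\Delta\phi|\le C\delta^2/h=o(1).
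\end{equation}

\step3 The function $\zeta\mapsto\gamma(-\max\rho-\zeta^2)$ is positive and harmonic for $\re\zeta>0$. It is asymptotic to $\zeta/h$ along the real axis. By the Herglotz representation, it is at least $\re\zeta/h$. Hence $\gamma(e+\ii y)\ge c|y|/h$ on bounded sets.

Consider a component of $I\setminus\sigma(P)$ of length $s$. For $e$ in its middle half, the mean value property on a circle of radius $s/8$ gives $\gamma(e)\ge cs/h$. By \eqref{eq:avg}, the lengths of the components satisfy $\sum s^2=o(h)$. By the min--max principle, there are $O(1/h)$ components. The Cauchy--Schwarz inequality now gives $\sum s=o(1)$.
\end{proof}

To prove (ii), let $P_j=-h^2\partial^2-\rho_j$ and $b=\min_j\min\rho_j$. By separation of variables, $h^{-2}\in\sigma(H_{I,\rho})$ exactly when $0\in\sum_j\sigma(P_j)$.

For $j\ge3$, Lemma~\ref{lem:full} provides $e_j\in\sigma(P_j)$ tending to zero with $h$. The sets $\sigma(P_1)$ and $-\sigma(P_2)-\sum_{j\ge3}e_j$ each cover $[-b/2,b/2]$ up to a set of measure $o(1)$. They therefore intersect for all small $h$. \qed

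\section{Concluding remarks}

Continuity does not restore the Bethe--Sommerfeld property. It fails for generic continuous media, both for divergence-form operators and for the nonmagnetic isotropic Maxwell system. For matrix coefficients it fails generically at every H\"older exponent below $1/2$, and for additive media that exponent is the threshold. Going beyond $1/2$ would need a different mechanism: a complete set of Bragg mirrors of amplitude $N^{-\alpha}$ at frequency $N$ has total length at least of order $N^{2\alpha-1}$, and no longer fits in a period cell.

\end{document}
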